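# Blow-up in finite and infinite time for positive solutions of the three-dimensional energy-critical heat equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study nonnegative solutions of $u_t=\Delta u+u^5$ in dimension three, without symmetry or energy assumptions. In $\mathbb R^3$ and in bounded convex domains, finite-time blow-up is always of type I. In a bounded convex domain, every global solution either decays or concentrates at finitely many points. We determine exactly which sets of points occur and the exact growth rate, which is exponential or linear in $t$. Threshold solutions are global and obey this description. In every smooth bounded domain, infinite-time blow-up can occur at any prescribed point.

## 1. Introduction

Let $\Omega$ be $\mathbb R^3$ or a smooth bounded domain in $\mathbb R^3$. Consider
$$u_t=\Delta u+u^5\ \text{ in }\Omega\times(0,T),\qquad u|_{\partial\Omega}=0,\qquad 0\le u(0)\in L^\infty(\Omega),\tag{1.1}$$
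where $T$ is the maximal existence time. The *bubbles* are the steady states
$$U_{\mu,\xi}(x)=\mu^{-1/2}U\big((x-\xi)/\mu\big),\qquad U(y)=(1+|y|^2/3)^{-1/2}.$$

### Previous results

*Finite time.* Blow-up is of type I if it occurs at the ODE rate, and of type II otherwise. At the critical exponent, type II blow-up of nonnegative solutions has been excluded for radial solutions [FHV, MM], and without symmetry in dimensions $n\ge7$ by Wang and Wei [WW]. Dimensions $3\le n\le6$ are listed as open in [WW] and [AdP]. Sign-changing type II solutions exist for $n=3$ [dP+].

*Infinite time.* Ni, Sacks and Tavantzis [NST] obtained the threshold between decay and blow-up as a global weak solution. For radially decreasing data in a ball it is classical and unbounded [GV], and Galaktionov and King [GaK] found $\log\|u\|_\infty\sim\pi^2t/4$ in the unit ball of $\mathbb R^3$. Without symmetry, bubble decompositions along time sequences are known [Du, Su]. They determine neither the points nor the rate.

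Particular bubbling solutions were constructed for $n\ge5$ in [CdPM]. For $n=3$, Ageno and del Pino [AdP] constructed one-bubble solutions at points $q$ satisfying $3\gamma(q)<\lambda_1$, with $\gamma$ defined below. Recent classification results on $\mathbb R^n$ treat $n\ge7$ [CMR, KM] or radial solutions [Kim].

### New results

**Theorem 1.** *Suppose $T<\infty$.*

*(a) If $\Omega$ is $\mathbb R^3$ or bounded and convex, then $\|u(t)\|_\infty\le C(T-t)^{-1/4}$. In any bounded $\Omega$ this bound holds on compact subsets.*

*(b) At every blow-up point $x_0\in\Omega$, $(T-t)^{1/4}u(x_0+\sqrt{T-t}\,y,t)\to\kappa:=4^{-1/4}$ locally uniformly in $y$. In particular $\iint u_t^2=\infty$ near $(x_0,T)$.*

Now let $\Omega$ be bounded, with first Dirichlet eigenvalue $\lambda_1$. Put $\Gamma(x)=1/(4\pi|x|)$. For $\lambda<\lambda_1$, write the Green function of $-\Delta-\lambda$ as $G_\lambda(x,y)=\Gamma(x-y)-H_\lambda(x,y)$. A *configuration* is a tuple $q=(q_1,\dots,q_k)$ of $k\ge1$ distinct points of $\Omega$. Define
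$$M_\lambda(q)_{ii}=H_\lambda(q_i,q_i),\qquad M_\lambda(q)_{ij}=-G_\lambda(q_i,q_j)\quad(i\ne j).$$
There is a unique $\gamma=\gamma(q)<\lambda_1$ at which the least eigenvalue of $M_\lambda(q)$ vanishes (Section 5). Let $b$ be the positive null vector for which
$$\Phi_q=\sum_i b_iG_\gamma(\cdot,q_i)$$
has unit $L^2$ norm.

A global solution *bubbles at $q$* if $\|u(t)-\sum_iU_{\mu_i(t),\xi_i(t)}\|_{H^1(\Omega)}\to0$ for some $\mu_i(t)\to0$ and $\xi_i(t)\to q_i$. Write $N(t)=\|u(t)\|_2$.

**Theorem 2.** *Let $\Omega$ be bounded and convex, and $T=\infty$. Either $u\to0$ uniformly, or $u$ bubbles at a configuration $q$ with $\gamma(q)\ge0$. In the second case, as $t\to\infty$,*
$$\frac{u}{N}\to\Phi_q\ \text{ in }L^2,\qquad \mu_i^{1/2}\sim\frac{b_iN}{4\pi\sqrt3},\qquad \|u\|_\infty\sim\frac{4\pi\sqrt3}{N\min_i b_i}.\tag{1.2}$$
*If $\gamma(q)=0$ then $\nabla\gamma(q)\neq0$. For some $\ell>0$,*
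$$N(t)\sim \ell e^{-\gamma(q)t}\ \text{ if }\gamma(q)>0,\qquad N(t)\sim\frac{\sqrt{2S}}{|\nabla\gamma(q)|\,t}\ \text{ if }\gamma(q)=0,\tag{1.3}$$
*where $S=\sqrt3\pi^2/4$.*

**Theorem 3.** *Let $\Omega$ be any smooth bounded domain. If $\gamma(q)>0$, or if $\gamma(q)=0$ and $\nabla\gamma(q)\neq0$, then some positive solution bubbles at $q$ and satisfies (1.2)–(1.3).*

In a convex domain, therefore, $q$ occurs if and only if $M_0(q)$ is positive semidefinite. For $k=1$ we always have $\gamma(q)>0$, so the condition $3\gamma(q)<\lambda_1$ of [AdP] is unnecessary. For every $k\ge2$ both rates in (1.3) occur. Indeed, $\gamma>0$ for separated points near $\partial\Omega$, and $\gamma<0$ near an interior collision.

**Corollary 4.** *Let $\Omega$ be bounded and convex, and let $0\le\varphi\in L^\infty$ be nonzero. There is $\alpha^*\in(0,\infty)$ such that the solution with datum $\alpha\varphi$ decays for $\alpha<\alpha^*$ and has type I blow-up for $\alpha>\alpha^*$. For $\alpha=\alpha^*$ it is global and classical, and it bubbles as in Theorem 2.*

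We do not treat dimensions $4,5,6$, boundary blow-up in nonconvex domains, or the classification of all global solutions in nonconvex domains.

### Method

The main tool is Proposition 3.5. After division by its size away from the concentration points, a concentrating positive solution converges to a solution of a *linear* heat equation. The limit has poles $A_i(t)\Gamma(x-q_i)$, and its regular part vanishes at each pole. Positive solutions of this linear problem cannot die out in finite time, which gives Theorem 1. Its lowest eigenvalue is $\gamma(q)$, which gives Theorem 2.

In the radial case this linear problem appears in the matched expansions of [FHV, GaK]. The matrix $M_\lambda$ appears for the Brezis–Nirenberg problem in [MS].

## 2. Preliminaries

"Solution" means nonnegative classical solution. We pass to subsequences freely. Put
$$e(v)=\tfrac12|\nabla v|^2-\tfrac16v^6,\qquad E(v)=\int e(v),\qquad d(v)=\inf_{\mu,\xi}\|\nabla(v-U_{\mu,\xi})\|_{L^2(\mathbb R^3)}.$$
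Then $E(U)=S$, $\int U^6=\int|\nabla U|^2=3S$ and $\int U^5=4\pi\sqrt3$.

We use the standard *iteration lemma*: if $F\ge0$ is bounded on $[0,1]$ and $F(a)\le\frac12F(b)+A(b-a)^{-p}$ for all $a<b$, then $F(0)\le C_pA$.

### 2.1. Known facts

**(F1)** [CGS] The positive solutions of $\Delta v+v^5=0$ in $\mathbb R^3$ are the bubbles.

**(F2)** (Figalli–Glaudo [FG, §3], with Struwe's compactness theorem [St].) Let $0\le v\in\dot H^1(\mathbb R^3)$, $\|\nabla v\|_2\le\Lambda$ and $\varepsilon=\|\Delta v+v^5\|_{\dot H^{-1}}$. There are at most $C_\Lambda$ bubbles $W_i$, possibly none, with
$$\Big\|\nabla\Big(v-\sum W_i\Big)\Big\|_2+\sum_{i\ne j}\int W_i^5W_j\le C_\Lambda\varepsilon .$$
Expanding the energy gives $\operatorname{dist}(E(v),S\mathbb Z)\le C_\Lambda\varepsilon$. If $d(v)$ is small, then $d(v)\le C\varepsilon$.

**(F3)** (Nondegeneracy [BE].) If $d(v)$ is small, it is attained at a bubble $W$, and $\rho=v-W$ satisfies
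$$\int\big(|\nabla\rho|^2-5W^4\rho^2\big)\ge c\|\nabla\rho\|_2^2-C\Big(\int W^5\rho\Big)^2.$$

**(F4)** For $D'\Subset D$ there is a scale-invariant $\varepsilon_0>0$ such that, if $v\in H^2(D)$ and $\|v\|_{L^6(D)}\le\varepsilon_0$, then
$$\|v\|_{H^2(D')}+\|v^5\|_{L^2(D')}\le C\big(\|v\|_{L^2(D)}+\|\Delta v+v^5\|_{L^2(D)}\big).$$
This also holds up to $\partial\Omega$ under the Dirichlet condition. It follows from $\|v^5\|_2\le C\|v\|_6^4\|v\|_{H^2}$, local $H^2$ estimates and the iteration lemma.

**(F5)** Let $\varphi_1$ be the first Dirichlet eigenfunction of a bounded domain, with $\int\varphi_1=1$. For a solution in that domain, $m=\int u\varphi_1$ satisfies $m'\ge-\lambda_1m+m^5$. Hence $e^{\lambda_1t}m$ is nondecreasing and $m\le C(\lambda_1^{1/4}+(T-t)^{-1/4})$. No boundary condition on $u$ is needed.

**(F6)** For a solution in a connected open set $D$, a compact $K\subset D$ and $t_1<t_2$, comparison with the heat equation gives $\inf_Ku(t_2)\ge c\int_Ku(t_1)$. The constant is locally uniform in $t_2-t_1>0$.

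In a bounded domain we also have
$$E'=-\|u_t\|_2^2,\qquad \tfrac12(N^2)'=-2E+\tfrac23\int u^6=2\|\nabla u\|_2^2-6E.\tag{2.1}$$
Since $\int u^6\ge cN^6$, a global solution has $E\ge0$ and bounded $N$. If $T<\infty$, then $N^2\le C(T-t)^{-1/2}$, and hence
$$\int_{T/2}^t\int_\Omega(|\nabla u|^2+u^6)\le C(T-t)^{-1/2}.\tag{2.2}$$

### 2.2. The Giga–Kohn energy

This subsection localizes the identities of [GiK]. Fix a centre $z=(x_0,t_0)$ and a cutoff $\chi(x)$ equal to $1$ near $x_0$. Put
$$\tau=t_0-t=e^{-s},\qquad w(y,s)=\tau^{1/4}u(x_0+\sqrt\tau y,t).$$
Then $w_s=\Delta w-\frac12y\cdot\nabla w-\frac14w+w^5$. Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_*$ refer to $L^2(\chi^2e^{-|y|^2/4}dy)$, and set
$$\mathcal E_z=\tfrac12\|\nabla w\|_*^2+\tfrac18\|w\|_*^2-\tfrac16\|w^3\|_*^2,\qquad \mathcal R=Ce^{-c/\tau}\int_{\operatorname{supp}\chi}(|\nabla u|^2+u^2+u^6)\,dx.$$

Test the equation with $w_s$, with $w$, and with $y\cdot\nabla w+\frac12w-\frac1{12}|y|^2w$. Terms containing a derivative of $\chi$ are supported in $|y|\ge c\tau^{-1/2}$. For bounded $\tau$ we obtain
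$$\mathcal E_z'\le-\tfrac12\|w_s\|_*^2+\mathcal R,\tag{2.3}$$
$$\langle w,w_s\rangle=\tfrac23\|w^3\|_*^2-2\mathcal E_z+O(\mathcal R)=2\|\nabla w\|_*^2+\tfrac12\|w\|_*^2-6\mathcal E_z+O(\mathcal R),\tag{2.4}$$
$$\tfrac16\big\||y|\nabla w\big\|_*^2=-\big\langle w_s,\ y\cdot\nabla w+\tfrac12w-\tfrac1{12}|y|^2w\big\rangle+O(\mathcal R).$$
Integrating $\operatorname{div}(|y|^2y\,w^2\chi^2e^{-|y|^2/4})$ gives $\||y|^2w\|_*^2\le C(\||y|\nabla w\|_*^2+\|w\|_*^2+\mathcal R)$. Therefore
$$\big\||y|\nabla w\big\|_*^2\le C\|w_s\|_*\big(\|w_s\|_*+\|w\|_*\big)+C\mathcal R.\tag{2.5}$$
For solutions on $\mathbb R^3$ we take $\chi\equiv1$. Then $\mathcal R=0$ and $\mathcal E_z'=-\|w_s\|_*^2$, with no restriction on $\tau$.

**Blow-up limits.** Let $Q_j$ be backward or two-sided parabolic cylinders of radius $r_j$ based at $z_j^0$. Suppose that solutions $u_j$ satisfy $r_ju_j(z_j^0)^2\to\infty$. The doubling lemma [PQS] gives points $z_j\in Q_j$ about which rescalings of $u_j$ converge smoothly to a bounded solution $v$ with $v(0,0)=1$. This limit is ancient for backward cylinders and entire for two-sided ones.

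Let $\mathcal D(v)=\int_{\mathbb R}\|w_s\|_*^2\,ds$, computed for $v$ with centre $(0,0)$. It is positive, because $w\to0$ as $s\to\infty$ and $w\not\equiv0$. Since $u_j$ is smooth at $z_j$, we have $\mathcal E_{z_j}(+\infty)=0$. By (2.3) and Fatou's lemma,
$$0<\mathcal D(v)\le2\liminf_j\Big(\mathcal E_{z_j}(s_j)+\int_{s_j}^\infty\mathcal R\,ds\Big),\tag{2.6}$$
where $s_j$ corresponds to any time preceding $Q_j$.

**Lemma 2.1.** *For each $\eta>0$ there is $\varepsilon>0$ such that a solution on $B_2\times(-4,0]$ with $\iint(|\nabla u|^2+u^6)\le\varepsilon$ satisfies $u(0,0)\le\eta$.*

*Proof.* Take solutions $u_j$ for which the integral tends to $0$. At suitable times in $(-3,-2)$, the right side of (2.6) tends to $0$ uniformly for centres in $B_1\times[-1,0]$. So $u_j$ is locally bounded in $B_1\times(-1,0]$, and interior estimates give $u_j(0,0)\to0$. ∎

**Lemma 2.2.** *Let $u_j$ be solutions in $D\times I$ with $u_j,\partial_tu_j\to0$ and $\nabla u_j$ bounded, all in $L^2_{\rm loc}$. Suppose that $e(u_j(t_j))$ tends in distributions to a finite sum $\sum\Theta_i\delta_{q_i}$, for some $t_j$ in a compact subset of $I$. Then $e(u_j(t))$ has the same limit locally uniformly in $t$, and $u_j\to0$ locally uniformly in $(D\setminus\{q_i\})\times I$.*

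*Proof.* For $\varphi\in C_c^\infty(D)$,
$$\frac d{dt}\int\varphi\, e(u)=-\int\varphi u_t^2-\int u_t\nabla u\cdot\nabla\varphi,\qquad \int\varphi(u^6-|\nabla u|^2)=\int\big(\varphi uu_t-\tfrac12u^2\Delta\varphi\big).\tag{2.7}$$
The first identity gives the first claim. With the second, it shows that $|\nabla u_j|^2+u_j^6\to0$ in $L^1_{\rm loc}$ away from the $q_i$. Apply Lemma 2.1. ∎

## 3. The linear limit of a concentrating solution

For $0\le v\in H^2(\mathbb R^3)$ supported in $B_R$, write
$$g=\Delta v+v^5,\qquad \tilde v=\Gamma*v^5,\qquad \phi=v-\tilde v=-\Gamma*g.$$
Then
$$\|\phi\|_{C^{1/2}}+\|\nabla\phi\|_2+\|\nabla\phi\|_6+\|D^2\phi\|_2\le C_R\|g\|_2 .$$

The first lemma improves the linear energy estimate in (F2) to a quadratic one, by applying (F2) to $\tilde v$ as well as to $v$.

**Lemma 3.1.** *If $|E(v)|\le\Lambda$, then, with $C=C(R,\Lambda)$, we have $\|v\|_2\le C\|g\|_2$ and*
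$$\operatorname{dist}(E(v),S\mathbb Z)\le C\|g\|_2^{7/4}\big(\|v\|_1+\|v^5\|_1\big)^{1/4}.$$

*Proof.* Put $\varepsilon=\|g\|_{\dot H^{-1}}=\|\nabla\phi\|_2$. Since $g$ has compact support,
$$\varepsilon\le C\|g\|_{H^{-1}}\le C\|g\|_2^{3/4}\|g\|_{H^{-4}}^{1/4},\qquad \|g\|_{H^{-4}}\le C(\|v\|_1+\|v^5\|_1).$$
It suffices to prove $\|v\|_2\le C\varepsilon$ and $\operatorname{dist}(E(v),S\mathbb Z)\le C\varepsilon\|g\|_2$. The identity $\|\nabla v\|_2^2=3E(v)+\frac12\int gv$ gives $\|\nabla v\|_2\le C(1+\varepsilon)$. Both claims are thus clear unless $\varepsilon$ is small, which we now assume.

By (F2), $v=\sum W_i+\rho$ with $\|\nabla\rho\|_2\le C\varepsilon$. Let $\mu_i$ be the scale of $W_i$. Since $v=0$ outside $B_R$,
$$c\min(1,\mu_i^{1/2})\le\|W_i\|_{L^6(\mathbb R^3\setminus B_R)}\le C\varepsilon .$$
Also $\|W_i\|_{L^2(B_R)}+\|W_i\|_{24/5}^4\le C\mu_i^{1/2}$. Hence $\|v\|_2+\|v\|_{24/5}^4\le C\varepsilon$, and
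$$\|\Delta\tilde v+\tilde v^5\|_{6/5}=\|\tilde v^5-v^5\|_{6/5}\le C\big(\|\phi\|_\infty\|v\|_{24/5}^4+\|\phi\|_6^5\big)\le C\varepsilon\|g\|_2.\tag{3.1}$$
Apply (F2) to $\tilde v\ge0$ to get $\operatorname{dist}(E(\tilde v),S\mathbb Z)\le C\varepsilon\|g\|_2$. Taylor's formula at $v$ gives $|E(v)-E(\tilde v)|\le C\varepsilon^2$. ∎

**Lemma 3.2 (dissipation estimate).** *Let $v\ge0$ be smooth on $\mathbb R^3\times[0,3]$ and supported in $B_R$, with $v_t=\Delta v+v^5+h$. Suppose that*
$$\|v(t)\|_1+\|h(t)\|_2\le m,\qquad |E(v(t))|\le\Lambda,\qquad \operatorname{osc}_{[0,3]}E(v)\le S/2.$$
*Then $\int_1^2\|v_t\|_2^2\,dt+\sup_{[1,2]}\|v\|_2^2\le C(R,\Lambda)\,m^2$.*

*Proof.* Integrating the equation gives $\int_0^3\|v^5\|_1\le Cm$. Also
$$E(v)'=-\int g(g+h)\le-\tfrac12\|g\|_2^2+\tfrac12m^2 .$$
Put $F(a)=\int_{1-a}^{2+a}\|g\|_2^2$. Let $0\le a<b\le1$ and $\delta=b-a$. By Chebyshev's inequality there are times $t_-\in(1-b,1-a)$ and $t_+\in(2+a,2+b)$ at which
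$$\|g\|_2^2\le3F(b)/\delta,\qquad\|v^5\|_1\le Cm/\delta .$$
The energies at $t_\pm$ differ by at most $S/2$. Their difference is therefore bounded by the sum of their distances to $S\mathbb Z$. Lemma 3.1 gives
$$F(a)\le Cm^2+C\delta^{-9/8}F(b)^{7/8}m^{1/4}\le\tfrac12F(b)+C\delta^{-9}m^2.$$
The iteration lemma gives $F(0)\le Cm^2$. This bounds $v_t$, and it bounds $\|v\|_2$ at one time in $[1,2]$ by Lemma 3.1. Integration in time finishes the proof. ∎

**Lemma 3.3 (Pohozaev estimate).** *Suppose $v\le C_0U_{\mu,\xi}+\rho$, with $\xi\in B_R$ and $\mu\le1$. For $r>0$ and $C=C(R,r,C_0)$,*
$$|\phi(\xi)|\int v^5\le C\mu\|g\|_{L^2(B_r(\xi))}+C\big(\mu^{3/2}+\|\rho\|_6^5\big)\|g\|_2.$$

*Proof.* Translate $\xi$ to $0$. Integration by parts gives $\int v^5(\frac12v+x\cdot\nabla v)=0$. Symmetrizing the double integral and using the homogeneity of $\Gamma$ gives $\int v^5(\frac12\tilde v+x\cdot\nabla\tilde v)=0$. Subtracting,
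$$\tfrac12\phi(0)\int v^5=-\int v^5L\phi,\qquad L\phi=\tfrac12(\phi-\phi(0))+x\cdot\nabla\phi .$$
We have $\|L\phi\|_{L^6(B_{2R})}\le C\|g\|_2$. So $\rho$ and the part of $U_{\mu,0}$ outside $B_{r/2}$ contribute at most $C(\|\rho\|_6^5+\mu^{5/2})\|g\|_2$.

In $B_{r/2}$, split $\phi$ into the potential of $g1_{B_r}$ and a remainder with Lipschitz constant $C\|g\|_2$. The claim follows from
$$\int U_{\mu,0}^5|x|^{1/2}+\big\||x|U_{\mu,0}^5\big\|_{6/5}=C\mu,\qquad\int U_{\mu,0}^5|x|=C\mu^{3/2}.\qquad∎$$

The next lemma adapts the "isolated simple blow-up" argument of Schoen and Li–Zhu [LZ] to an $L^2$ error.

**Lemma 3.4.** *Let $B$ be a ball centred at $q$, and let $u_j\in C^2(\bar B)$ satisfy*
$$u_j\ge m_j>0,\qquad\|\Delta u_j+u_j^5\|_{L^2(B)}\le Km_j .$$
*Suppose that $\max u_j=u_j(x_j)=1/a_j\to\infty$ and $x_j\to q$. Then, along a subsequence, $m_j\le Ca_j$. Moreover, on a fixed neighbourhood of $q$,*
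$$e(u_j)\rightharpoonup S\delta_q,\qquad \frac{u_j}{a_j}\to\frac{\sqrt3}{|x-q|}+\psi\ \text{ in }L^2,\qquad \psi\in H^2,\quad\psi(q)=0.$$

*Proof.* Translate $x_j$ to $0$ and put $\mu_j=a_j^2$. The functions $a_ju_j(\mu_j\,\cdot)$ have maximum $1$ at $0$. They solve the stationary equation with $L^2$ error at most $K\mu_jm_j\le Ka_j$. By (F1) they converge locally uniformly to $U$.

Let $r_j$ be the largest radius, at most half that of $B$, such that $|x|u_j\le2a_j$ in $B_{r_j}$. Since $|y|U<\sqrt3<2$, we have $\nu_j:=\mu_j/r_j\to0$. Also $m_j\le2a_j/r_j$. The function $\hat u_j=r_j^{1/2}u_j(r_j\,\cdot)$ satisfies
$$\hat u_j\le CU_{\nu_j,0}\ \text{ in }B_1,\qquad \|\Delta\hat u_j+\hat u_j^5\|_2\le Kr_jm_j\le2Kr_j^{1/2}\nu_j^{1/2}.\tag{3.2}$$
By dominated convergence, $\nu_j^{-1/2}\hat u_j^5\rightharpoonup4\pi\sqrt3\,\delta_0$ in $B_1$.

Let $v=\chi\hat u_j$, where $\chi\in C_c^\infty(B_1)$ is a cutoff equal to $1$ on $B_{1/2}$. By (F4) on an annulus, $\|g\|_2\le C\nu_j^{1/2}$. Thus $\nu_j^{-1/2}\phi$ is bounded in $H^2_{\rm loc}$, and Lemma 3.3 gives $|\phi(0)|\le C\nu_j$. Consequently
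$$Z_j:=\nu_j^{-1/2}\hat u_j\to\sqrt3/|x|+\psi\ \text{ in }L^2(B_{1/2}),\qquad\psi\in H^2,\quad\psi(0)=0.\tag{3.3}$$
If $r_j$ stays away from $0$, this proves the lemma. The claim about $e(u_j)$ follows from $u_j^6\rightharpoonup3S\delta_q$ and from testing the equation with $\varphi u_j$.

Suppose that $r_j\to0$. Then $Z_j\ge0$ is defined on balls exhausting $\mathbb R^3$. By (3.2) it is superharmonic up to an error tending to $0$ in $L^2$. Monotonicity of spherical means bounds $Z_j$, and hence $\Delta Z_j$, in $L^1_{\rm loc}$. So $Z_j\to Z$ in $L^2_{\rm loc}$, where $Z\ge0$ is superharmonic.

By the Riesz representation, $Z-\sqrt3/|x|$ is nonnegative and superharmonic. It vanishes at $0$ by (3.3), so $Z=\sqrt3/|x|$. In particular $\nu_j^{-1/2}\hat u_j^5\to0$ in $L^1$ on $\{1/2<|x|<2\}$. Since $\hat u_j\le\nu_j^{-1/2}$, also $\hat u_j\to0$ in $L^6$ there.

By (F4), $Z_j$ is bounded in $H^2$ near the unit sphere. It therefore converges uniformly to $\sqrt3$ on that sphere. But its maximum there equals $2$ by the choice of $r_j$, a contradiction. ∎

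**Proposition 3.5.** *Let $B$ be a ball centred at $q$, $I$ an open interval, $u_j$ solutions in $B\times I$, and $0<m_j\to0$. Assume the following, locally uniformly in $t\in I$.*

1. *For compact $K\subset B$, $\inf_Ku_j\ge c_Km_j$ and $\int_Ku_j\le C_Km_j$.*
2. *$u_j\to0$ locally uniformly in $B\setminus\{q\}$.*
3. *$e(u_j)\to\Theta\delta_q$ in distributions, with $\Theta>0$ constant.*

*Then $\Theta=S$. A subsequence of $u_j/m_j$ converges in $C_{\rm loc}(I;L^2_{\rm loc}(B))$ to a function $V$ with $V_t\in L^2_{\rm loc}$. For almost every $t$,*
$$V=A(t)\Gamma(\cdot-q)+\psi,\qquad\psi\in H^2_{\rm loc},\qquad\psi(q,t)=0,\qquad V_t=\Delta\psi.\tag{3.4}$$

*Proof.* Away from $q$ the potential $u_j^4$ is bounded. Linear parabolic estimates then bound $u_j/m_j$ and its derivatives there. Lemma 3.2, rescaled and applied to $\chi u_j$, shows that $\partial_tu_j/m_j$ is bounded in $L^2_{\rm loc}(B\times I)$.

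Consider times $t_j$, in a compact subset of $I$, at which $\partial_tu_j/m_j$ is bounded in $L^2$ near $q$. The maximum of $u_j(t_j)$ near $q$ tends to infinity. Otherwise a subsequence would tend to $0$ in $H^1_{\rm loc}$, contrary to $\Theta>0$. So Lemma 3.4 applies. It gives $\Theta=S$ and $m_j\le Ca_j$, and the $L^1$ bound then gives $a_j\le Cm_j$. Thus $u_j(t_j)/m_j$ is precompact in $L^2_{\rm loc}$, and every limit has the spatial form in (3.4).

Such times exist in every subinterval of $I$, and $u_j/m_j$ is equicontinuous with values in $L^2_{\rm loc}$. The Arzelà–Ascoli theorem gives $V$. By Fatou's lemma, almost every fixed $t$ is such a time along a further subsequence. Finally, $V$ is caloric away from $q$, which gives $V_t=\Delta\psi$. ∎

## 4. Proof of Theorem 1

We use the notation of Section 2.2.

**Lemma 4.1.** *Suppose that along a sequence of times $\|w_s\|_*+\mathcal R\to0$, $\mathcal E\to\Theta\in\mathbb R$, and $\chi=1$ on balls exhausting $\mathbb R^3_y$. Then, along a subsequence, $\|w-c\|_*\to0$ for some $c\in\{0,\kappa\}$, and*
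$$|\nabla w|^2\,dy\rightharpoonup3(\Theta-\Theta_c)\delta_0,\qquad\Theta_0=0,\quad\Theta_\kappa=\pi^{3/2}/3.$$
*If $c=0$, then $e(w)\rightharpoonup\Theta\delta_0$, and either $\Theta=0$ or $\Theta\ge S$.*

*Proof.* By (2.4) and $\|w\|_*^6\le C\|w^3\|_*^2$, both $\|w^3\|_*$ and $\|\nabla w\|_*$ are bounded. By (2.5), $\||y|\nabla w\|_*\to0$. The weak limit is therefore a constant $c\ge0$, and $c^5=c/4$. Rellich's theorem and the $L^6$ bound give $\|w-c\|_*\to0$. The second identity in (2.4) now gives the limit of $|\nabla w|^2$.

If $c=0$, testing the equation with $\varphi w$ shows that $w^6$ has the same limit $3\Theta\delta_0$. The sharp Sobolev inequality gives $\Theta=0$ or $\Theta\ge S$. ∎

**Proposition 4.2.** *Let $z=(x_0,T)$ with $x_0\in\Omega$. Then $\Theta=\lim_{s\to\infty}\mathcal E_z(s)$ exists. Either $\Theta=0$, or $\Theta=\Theta_\kappa$ and $w\to\kappa$ in $L^2_{\rm loc}$.*

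*Proof.* By (2.2), $\int^\infty\mathcal R\,ds<\infty$. So $\Theta\in[-\infty,\infty)$ exists by (2.3). If $\Theta<0$, then (2.4) shows that $Y=\frac12\|w\|_*^2-C\int_s^\infty\mathcal R$ eventually satisfies $Y'\ge c+cY_+^3$. This is impossible on a half-line. Hence $\Theta\ge0$ and $\int^\infty\|w_s\|_*^2<\infty$.

Choose $s_n\in[n,n+1]$ with $\|w_s\|_*+\mathcal R\to0$. Apply Lemma 4.1 at these times and integrate between them. We find that $\|w\|_*$ is bounded and that $w(s)\to c$ in $L^2_{\rm loc}$ as $s\to\infty$, for a single $c\in\{0,\kappa\}$. Put
$$u^\sigma(x,t)=|t|^{-1/4}w\big(x/\sqrt{|t|},\ \sigma-\log|t|\big),\qquad t<0.$$
These rescalings of $u$ are solutions, and $\partial_tu^\sigma=|t|^{-5/4}(w_s+\frac14w+\frac12y\cdot\nabla w)$.

*Case $c=\kappa$.* Consider $w(s_n)=u^{s_n}(-1)$ on $B_1$. It is bounded below by a positive constant, by (F6). By (2.5), $\Delta w+w^5=\partial_tu^{s_n}(-1)$ is bounded in $L^2_{\rm loc}$. Away from $0$ we have $w(s_n)\to\kappa$ in $H^1_{\rm loc}$, so $w(s_n)$ is locally bounded there by (F4).

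Lemma 3.4, with $m_j$ constant, now shows that $w(s_n)$ is bounded on $B_1$. It therefore converges in $H^1_{\rm loc}$, and $\Theta=\Theta_\kappa$.

*Case $c=0$.* Suppose that $\Theta>0$. By (2.4) and (2.5), Lemma 2.2 applies to $u^\sigma$ as $\sigma\to\infty$. This gives hypotheses 2 and 3 of Proposition 3.5, with $q=0$.

The positive function $\int_{B_1}w(s)\,dy$ tends to $0$. Choose $\sigma_j\to\infty$ at which it attains its maximum $m_j$ over $[\sigma_j,\infty)$. Then $u_j=u^{\sigma_j}$ satisfies
$$\int_{B_1}u_j(-1)=m_j,\qquad\int_{B_{\sqrt{|t|}}}u_j(t)\le m_j|t|^{5/4}\quad(-1\le t<0).\tag{4.1}$$
Apply (F6) from time $-1$ to $t$, and from $t$ to $t/2$. With (4.1), this gives hypothesis 1 on every ball for $I=(-1,0)$. We obtain a positive limit $V$ on $\mathbb R^3\times(-1,0)$ satisfying (3.4).

Let $\eta\in C_c^\infty(\mathbb R)$ be even and $r=|x|$. Then $\Delta(\eta/r)=\eta''/r-4\pi\eta(0)\delta_0$ and $\int\Gamma\eta''/r\,dx=0$. Since $\psi(0,t)=0$,
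$$\int V_t\,\frac\eta r\,dx=\int V\,\frac{\eta''}r\,dx .$$
Let $\bar V$ be the spherical mean of $V$. The last identity says that the even extension of $f=r\bar V$ solves the heat equation on $\mathbb R\times(-1,0)$. It is nonnegative and nonzero, so $f\ge c>0$ on $[-1,1]\times[-\frac12,0)$. Therefore
$$\int_{B_{\sqrt{|t|}}}V(t)=4\pi\int_0^{\sqrt{|t|}}rf\,dr\ge c|t|.$$
By (4.1) the left side is at most $|t|^{5/4}$. This is a contradiction as $t\to0$. ∎

*Proof of Theorem 1(a).* Suppose that $(T-t_j)^{1/4}u(x_j,t_j)\to\infty$ and $x_j\to x_0\in\Omega$. Since $\Theta\le\Theta_\kappa<2$, we can fix a time close to $T$ at which $\mathcal E_z(s)+\int_s^\infty\mathcal R<2$ for all centres $z=(x,t)$ near $(x_0,T)$ with $t\le T$.

Use two-sided cylinders of radius $\frac12\sqrt{T-t_j}$ about $(x_j,t_j)$. By (2.6) we obtain a bounded entire solution $v$ with
$$0<\mathcal D(v)\le4<S.$$
For $v$ we have $\mathcal E(-\infty)=\mathcal D(v)$. Apply Lemma 4.1 along a sequence $s\to-\infty$. The case $c=0$ is excluded by $0<\mathcal D(v)<S$. Since $v$ is global, (F5) on balls shows that the mean of $w$ over $B_R$ is at most $CR^{-1/2}$ for every $R$. This excludes $c=\kappa$ and proves the interior bound.

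If $\Omega=\mathbb R^3$, pass first to a smooth local limit of $u(x_j+\cdot,\cdot)$ on $\mathbb R^3\times(0,T)$. Proposition 4.2 applies to this limit, since its proof did not use maximality of $T$. The Gaussian energies at a fixed time converge, and the same argument applies.

If $\Omega$ is bounded and convex, we use the moving-plane estimate (see [NST]): for each $t_0\in(0,T)$,
$$u(x,t)\le Cm(t)\quad\text{in a fixed neighbourhood of }\partial\Omega,\qquad t_0\le t<T.\tag{4.2}$$
We recall its proof. By convexity, compactness and Hopf's lemma, every cap of $\Omega$ of sufficiently small height reflects into $\Omega$, and $u(t_0)$ increases under the reflection. The maximum principle preserves this. Each $x$ near $\partial\Omega$ is then the vertex of an interior cone of fixed size on which $u\ge u(x,t)$. Integrating against $\varphi_1$ gives (4.2). With (F5), this completes (a). ∎

*Proof of Theorem 1(b).* If $\Theta=0$ and $u$ is unbounded near $(x_0,T)$, then (2.6) with shrinking backward cylinders gives $0<\mathcal D(v)\le0$. So $w\to\kappa$ at a blow-up point, locally uniformly by (a). If $\iint u_t^2$ were finite, scale invariance would give $\partial_tu^\sigma\to0$ in $L^2_{\rm loc}$. This contradicts $u^\sigma\to\kappa|t|^{-1/4}$. ∎

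## 5. Dynamics near separated bubbles

From now on $\Omega$ is bounded and $m(t)=\int_\Omega u\varphi_1$.

### 5.1. The linear operator

The resolvent identity gives
$$A\cdot(\partial_\lambda M_\lambda)A=-\Big\|\sum A_iG_\lambda(\cdot,q_i)\Big\|_2^2.$$
The least eigenvalue of $M_\lambda$ thus decreases strictly. It tends to $+\infty$ as $\lambda\to-\infty$ and to $-\infty$ as $\lambda\uparrow\lambda_1$. By Perron–Frobenius it is simple, with a positive eigenvector. So $\gamma$ and $b$ are well defined and smooth in $q$, and
$$\nabla\gamma=b\cdot(\nabla_qM_\lambda)|_{\lambda=\gamma}\,b .$$

Define the point-interaction operator (compare [AGHH]) by $\mathcal H_qV=-\Delta\phi$ on the functions
$$V=\phi+\sum A_iG_0(\cdot,q_i),\qquad\phi\in H^2\cap H^1_0,\qquad\phi(q_i)=(M_0A)_i.$$
The last condition says that the regular part of $V$ vanishes at $q_i$. The operator is symmetric, with quadratic form $\|\nabla\phi\|_2^2+A\cdot M_0A$.

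For $\lambda<\gamma$, put $F=(-\Delta-\lambda)^{-1}f$. Then $(\mathcal H_q-\lambda)V=f$ is solved by $V=F+\sum A_iG_\lambda(\cdot,q_i)$ with $M_\lambda A=(F(q_i))_i$. Hence $\mathcal H_q$ is self-adjoint with compact resolvent. Its eigenfunctions below $\lambda_1$ correspond to null vectors of $M_\lambda$. Its lowest eigenvalue is therefore $\gamma(q)$, which is simple, with eigenfunction $\Phi_q$.

Since points have zero $H^1$ capacity, it follows that
$$\|\nabla\phi\|_2^2+A\cdot M_0(q)A\ge\gamma(q)\Big\|\phi+\sum A_iG_0(\cdot,q_i)\Big\|_2^2\qquad(\phi\in H_0^1,\ A\in\mathbb R^k).\tag{5.1}$$

### 5.2. Trapping

Fix $q$, and $r>0$ such that the closed balls $\bar B_{4r}(q_i)\subset\Omega$ are disjoint. Take cutoffs $\chi_i\in C_c^\infty(B_{3r}(q_i))$, equal to $1$ on $B_{2r}(q_i)$, such that $\chi_0=(1-\sum\chi_i^2)^{1/2}$ is smooth. Put
$$\Omega'=\Omega\setminus\bigcup\bar B_r(q_i),\qquad\Omega''=\Omega\setminus\bigcup\bar B_{2r}(q_i),\qquad X^2=N^2+\|u_t\|_2^2,$$
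$$v_i=\chi_iu,\qquad g_i=\Delta v_i+v_i^5,\qquad h_i=\partial_tv_i-g_i,\qquad\phi_i=v_i-\Gamma*v_i^5,$$
$$d_i=d(v_i),\qquad \zeta_i=q_i+\frac1S\int(x-q_i)\,e(v_i),\qquad \mathfrak d=\|u\|_{L^6(\Omega')}+\sum_i\big(d_i+|\zeta_i-q_i|\big).$$
Thus $\zeta_i$ is the centre of energy of $v_i$, and $\mathfrak d$ measures the distance to a sum of bubbles at $q$.

Suppose that $\mathfrak d\le\delta_1$, a fixed small constant. The function $h_i$ is supported in $\overline{\Omega''}$, and (F4) gives
$$\|u\|_{H^2(\Omega'')}+\|u^5\|_{L^2(\Omega'')}+\|g_i\|_2+\|h_i\|_2\le CX.\tag{5.2}$$
Since $\int g_i\nabla v_i=0$,
$$S\zeta_i'=-\int(x-q_i)g_i\,\partial_tv_i-\int h_i\nabla v_i,\qquad|\zeta_i'|+|E(v_i)'|\le CX^2.\tag{5.3}$$

Let $W_i=U_{\mu_i,\xi_i}$ attain $d_i$. Then
$$\mu_i+|\zeta_i-\xi_i|\le Cd_i^2.\tag{5.4}$$
Indeed, $\|W_i\|_{L^6(\mathbb R^3\setminus B_{3r}(q_i))}\le Cd_i$. This bounds $\mu_i$ and gives $\xi_i\in B_{3r}(q_i)$. Next let $\varphi\in C_c^\infty$ equal a component of $x-q_i$ on $B_{4r}(q_i)$. Then
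$$\int\varphi\,e(v_i)=\int\varphi\,e(W_i)-\int(v_i-W_i)\nabla W_i\cdot\nabla\varphi+O(d_i^2).$$
The first term is $S\varphi(\xi_i)+O(\mu_i)$ by radial symmetry, and the second is $O(d_i\mu_i^{1/2})$. This proves (5.4). It also shows that $N\le C\mathfrak d$.

**Lemma 5.1.** *If $\mathfrak d(t_0)$ and $J=\int_{t_0}^{t_1}X^2$ are sufficiently small, then on $[t_0,t_1]$*
$$d_i\le C\big(d_i(t_0)+J^{1/2}\big),\qquad\mathfrak d\le C\big(\mathfrak d(t_0)+J^{1/6}\big).$$
*The constants do not depend on the length of the interval.*

*Proof.* By continuity we may assume $\mathfrak d\le\delta_1$ throughout. Drop the index $i$ and put $\delta=d(t_0)+J^{1/2}$. By (5.2) and (5.3),
$$|E(v)-S|+\int_{t_0}^{t_1}\big(\|v_t\|_2^2+\|g\|_2^2\big)\le C\delta^2 .$$
For any bubble $W$ and small $\rho=v-W$,
$$E(v)-S=\tfrac12\int\big(|\nabla\rho|^2-5W^4\rho^2\big)+O(\|\nabla\rho\|_2^3).\tag{5.5}$$
Let $W$, of scale $\mu$, attain $d(t)$. We prove two estimates.

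First, for $|t'-t|\le2\mu^2$ we have $\|W^2(v(t')-v(t))\|_2\le\mu^{-1}\|v(t')-v(t)\|_2\le C\delta$. So (5.5) and continuity in $t'$ give
$$\|\nabla(v(t')-W)\|_2\le C(d(t)+\delta)\qquad(|t'-t|\le2\mu^2,\ t'\in[t_0,t_1]).\tag{5.6}$$

Second, at time $t$ let $\mathcal Q$ be the bilinear form of $-\Delta-5W^4$. Then $\mathcal Q(\rho,W)=-4\int W^5\rho$. Choose $Y\in C_c^\infty$ with $\|\nabla(Y-U)\|_2\le\eta$, and rescale it as $W$ is rescaled. The equation gives $\mathcal Q(\rho,Y)=-\int gY+O(d^2)$, so
$$\Big|\int W^5\rho\Big|\le C\eta d+C_\eta\mu\|g\|_2+Cd^2 .$$
With $\eta$ small, (F3) and (5.5) give
$$d(t)\le C(\delta+\mu\|g(t)\|_2).\tag{5.7}$$

Now suppose $d(t)\le C_1\delta$. By (5.6), on $[t,t+2\mu^2]\cap[t_0,t_1]$ we have $d\le C(C_1+1)\delta$, and the optimal scale lies in $[\mu/2,2\mu]$. If $t+2\mu^2\le t_1$, there is $t'\in[t+\mu^2,t+2\mu^2]$ with $\mu\|g(t')\|_2\le C\delta$. Then (5.7) gives $d(t')\le C_1\delta$, provided $C_1$ was fixed large enough.

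Iterate from $t_0$. The scales are bounded below because $v$ is bounded on $[t_0,t_1]$, so finitely many steps suffice. This proves the bound on $d_i$. The bound on $\mathfrak d$ follows from (5.3), (5.4) and $\frac d{dt}\int_{\Omega''}u^6\le CX^2$. ∎

### 5.3. Two differential inequalities

**Lemma 5.2.** *Let $\eta>0$.*

*(a) If $\mathfrak d\le\delta_1$, then*
$$\tfrac12(N^2)'\le-\gamma(\zeta)N^2+\eta\|u_t\|_2^2+C_\eta N^3\big(N+|\gamma(\zeta)|\big).$$

*(b) If $\gamma(q)=0$ and $\mathfrak d$ is small enough in terms of $\eta$, then*
$$\Big|\zeta'+\frac{N^2}{2S}\nabla\gamma(q)\Big|\le\eta N^2+C_\eta\|u_t\|_2^2.$$

*Proof.* (a) If $\|u_t\|_2\ge K_\eta N$ with $K_\eta$ large, the claim follows from Cauchy–Schwarz. Otherwise $X\le CN$, where constants now depend on $\eta$. By (F2), (5.2) and (5.4), $d_i\le CN$ and $\mu_i\le CN^2$. Hence
$$\int v_i^5|x-\xi_i|^\theta\le CN^{1+2\theta}\quad(0\le\theta\le1),\qquad u^5-\sum v_i^5=O(N^5).\tag{5.8}$$

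Put $A_i=\int v_i^5$ and $\phi=u-\int G_0(\cdot,y)u^5\,dy$. Then $\Delta\phi=u_t$ and $\|\phi\|_{H^2}\le C\|u_t\|_2$. By (5.8),
$$\Big\|u-\phi-\sum A_iG_0(\cdot,\xi_i)\Big\|_2\le CN^2,\qquad\phi(\xi_i)=\phi_i(\xi_i)+(M_0(\xi)A)_i+O(N^3).\tag{5.9}$$
Lemma 3.3 gives $A_i|\phi_i(\xi_i)|\le C(N^2\|u_t\|_2+N^4)$. Therefore
$$-\int uu_t=\|\nabla\phi\|_2^2+\int u^5\phi=\|\nabla\phi\|_2^2+A\cdot M_0(\xi)A+O\big(N^2\|u_t\|_2+N^4\big).\tag{5.10}$$
Now use (5.1) at $\xi$, the first part of (5.9), and $|\xi-\zeta|\le CN^2$.

(b) By (5.3), it suffices to show that $\zeta'/N^2\to-\nabla\gamma(q)/(2S)$ along any sequence with $\mathfrak d\to0$ and $\|u_t\|_2/N\to0$. Along such a sequence $\phi/N\to0$ and $A/N\to\bar A\ge0$. By (5.10), $\bar A\cdot M_0(q)\bar A=0$. The matrix $M_0(q)$ is positive semidefinite with kernel $\mathbb Rb$. So (5.9) gives $\bar A=b$ and $u/N\to\Phi_q$ in $L^2$. By (5.2) the convergence also holds in $H^1(\Omega'')$.

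Write $\chi_i\Phi_q=b_i\Gamma(\cdot-q_i)+\psi_i$, with $\psi_i$ smooth on $\mathbb R^3$. Then $h_i/N\to-\Delta\psi_i$. The first term in (5.3) is $o(N^2)$, so
$$\frac{S\zeta_i'}{N^2}\to\int\Delta\psi_i\,\nabla\big(b_i\Gamma(\cdot-q_i)+\psi_i\big)=b_i\nabla\psi_i(q_i)=-\tfrac12\,b\cdot(\nabla_{q_i}M_0)b=-\tfrac12\nabla_{q_i}\gamma.\qquad∎$$

## 6. The rate

Consider a global solution and a sequence $t_j\to\infty$ such that, locally uniformly in $s\in\mathbb R$,
$$e(u(t_j+s))\to\sum\Theta_i\delta_{q_i},\qquad u(t_j+s)\to0\ \text{ locally uniformly in }\bar\Omega\setminus\{q_i\}.\tag{6.1}$$
Then for $t=t_j+s$ with $s$ bounded, and compact $K\subset\bar\Omega\setminus\{q_i\}$,
$$\|u(t)\|_{C^3(K)}\le Cm(t),\qquad N(t)^2+\int_t^{t+1}\|u_t\|_2^2\le Cm(t+2)^2.\tag{6.2}$$
The first bound follows from the local maximum principle up to the boundary and Schauder estimates. Here we use $\int u^{1/3}\le Cm^{1/3}$ and $\sup_{[t-1,t]}m\le e^{\lambda_1}m(t)$. The second bound follows from the first and from Lemma 3.2, applied to each $v_i$ on $[t-1,t+2]$.

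**Proposition 6.1.** *Let $u$ be global, with $\int^\infty X^2<\infty$ and $\liminf_{t\to\infty}\mathfrak d=0$. Then $u$ bubbles at $q$, $\gamma(q)\ge0$, and (1.2) holds. If $\gamma(q)>0$ or $\nabla\gamma(q)\ne0$, then (1.3) holds.*

*Proof.* **Step 1: concentration.** Lemma 5.1 gives $\mathfrak d\to0$. So $u\to0$ in $L^6_{\rm loc}(\bar\Omega\setminus\{q_i\})$. By (F4) and $\|v\|_\infty^4\le C\|v\|_6^2\|v\|_{H^2}^2$, we have $\int^\infty\|u\|_{L^\infty(K)}^4\,dt<\infty$ for every compact $K\subset\bar\Omega\setminus\{q_i\}$.

The function $u\exp(-\int^t\|u\|^4_{L^\infty(K)})$ is subcaloric in $K$. The local maximum principle then shows that $u\to0$ locally uniformly away from the $q_i$. Hence $u$ bubbles at $q$, (6.1) holds for every sequence, and (6.2) holds for all large $t$.

Choose a time in $[t-1,t]$ at which $X\le Cm(t+2)$. Applying (F2) there, and then Lemma 5.1 and (5.4), we get
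$$d_i(t)+\mu_i(t)^{1/2}\le Cm(t+2).\tag{6.3}$$

**Step 2: convergence to the ground state.** Write $\gamma=\gamma(q)$ and fix $\beta>\lambda_1+|\gamma|$. Given $t_j\to\infty$, let $t_j^*$ maximize $e^{-\beta t}m(t)$ on $[t_j,\infty)$, and put $m_j=m(t_j^*)$. With (F5), $m(t_j^*+s)\le e^{\beta|s|}m_j$. By (6.2) and (6.3),
$$u(t_j^*+s)/m_j\to V(s)\quad\text{in }C_{\rm loc}(\mathbb R;L^2(\Omega)),\qquad V(0)\ne0 .$$

If $V(s_0)\ne0$, then (F6) and Proposition 3.5 give $V(s)=e^{-(s-s_0)\mathcal H_q}V(s_0)$ for $s\ge s_0$. If $V$ had a largest negative zero, letting $s_0$ decrease to it would give $V(0)=0$. So $V'=-\mathcal H_qV$ on all of $\mathbb R$. Since $\Phi_q\ge c\varphi_1$, (6.2) gives
$$\|V(s)\|_2\le C\int V(s+2)\Phi_q=C'e^{-\gamma s}.$$
Letting $s_0\to-\infty$ and using the spectral gap, we find $V=ce^{-\gamma s}\Phi_q$.

If $t_j^*-t_j\ge\theta>0$ along a subsequence, maximality would give $e^{\gamma\theta}\le e^{-\beta\theta}$, which is false. So $t_j^*-t_j\to0$. As $t_j$ was arbitrary,
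$$u(t+s)/N(t)\to e^{-\gamma s}\Phi_q\qquad(t\to\infty),\tag{6.4}$$
in $C_{\rm loc}(\mathbb R;L^2)$, and in $C^2$ away from the $q_i$. Since $N\to0$, we must have $\gamma\ge0$. Also $m(t+2)$ and $N(t)$ are comparable.

**Step 3: proof of (1.2).** By (6.3), $(v_i-W_i)/N$ is bounded in $\dot H^1$. Let $a$ be a limit point of $\mu_i^{1/2}/N$. By (6.4), $\Phi_q-a\sqrt3/|x-q_i|$ belongs to $H^1$ near $q_i$. This forces $4\pi\sqrt3\,a=b_i$.

By (5.6), after rescaling by $(\mu_i(t),\xi_i(t))$, the function $v_i$ tends to $U$ in $\dot H^1$ uniformly on a time interval of fixed length. Lemma 2.1, on cylinders of small fixed radius, bounds the rescaled solution. Interior estimates then give $\mu_i^{1/2}\|u-W_i\|_{L^\infty(B_r(q_i))}\to0$. This proves (1.2).

**Step 4: a recursion.** For large integers $n$ put
$$\gamma_n=\gamma(\zeta(n)),\qquad\Phi_n=\Phi_{\zeta(n)},\qquad P_n=\int u(n)\Phi_n\sim N(n).$$
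Let $t\in[n,n+1]$. By (5.3), (5.4) and (6.2), $|\xi_i(t)-\zeta_i(n)|\le CN^2$. The estimates (5.8) hold by (6.2) and (6.3).

Write $b_i^n=b_i(\zeta(n))$. On $B_{3r}(q_i)$ we have $\Phi_n=b_i^n\Gamma(\cdot-\zeta_i(n))+O(|x-\zeta_i(n)|)$. Testing the equation with $\Phi_n$ gives
$$\Big(\frac d{dt}+\gamma_n\Big)\int u\Phi_n=\int u^5\Phi_n-\sum b_i^nu(\zeta_i(n))=-\sum b_i^n\phi_i(\zeta_i(n))+O(N^3).$$
By Step 3, $W_i\le CU_{N^2,\zeta_i(n)}$ and $\int v_i^5\ge cN$. So Lemma 3.3 bounds the right side by $C(N\|u_t\|_2+N^3)$.

Next, $\|\Phi_{n+1}-\Phi_n\|_2\le C|\zeta(n+1)-\zeta(n)|^{1/2}\le CP_n$. Moreover
$$\|u(n+1)-P_{n+1}\Phi_{n+1}\|_2=o(P_n),\qquad\int\Phi_{n+1}(\Phi_{n+1}-\Phi_n)=\tfrac12\|\Phi_{n+1}-\Phi_n\|_2^2 .$$
Hence $\int u(n+1)(\Phi_{n+1}-\Phi_n)=o(P_n^2)$, and
$$P_{n+1}=e^{-\gamma_n}P_n+O\Big(P_n\int_n^{n+1}\|u_t\|_2\Big)+o(P_n^2).\tag{6.5}$$

If $\gamma>0$, then $P_n$ decays exponentially by (6.4). So does $\gamma_n-\gamma$, by (5.3). The error in (6.5) is $O(P_n^2)$, so $e^{\gamma n}P_n$ has a positive limit. With (6.4), this gives (1.3).

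**Step 5: the case $\gamma=0\neq\nabla\gamma(q)$.** We first show that
$$\int_n^{n+1}\|u_t\|_2^2=o(P_n^2).\tag{6.6}$$
Choose $t_-\in[n-1,n]$ and $t_+\in[n+1,n+2]$ at which $X\le CN$. At these times, (3.1) and (F2) give $d(v_i-\phi_i)\le CN^2$. Hence $E(v_i-\phi_i)=S+O(N^4)$. Since $\int v_i^4\phi_i^2=O(N^4)$, Taylor's formula gives
$$E(v_i)=S+\tfrac12\|g_i\|_{\dot H^{-1}}^2+O(N^3).$$
The two sequences $g_i(t_\pm)/P_n$ are bounded in $L^2$. By (6.4) they have the same limit away from $q_i$. So they have the same weak limit in $L^2$, and the same strong limit in $\dot H^{-1}$. Therefore
$$\int_{t_-}^{t_+}\!\!\int g_i\,\partial_tv_i=E(v_i(t_-))-E(v_i(t_+))=o(P_n^2).$$
In $B_{2r}(q_i)$ the integrand is $u_t^2$. In $\Omega''$ we have $u_t=o(P_n)$ by (6.4). This proves (6.6).

Put $p_n=|\nabla\gamma(q)|P_n/\sqrt{2S}$. Lemma 5.2(b) and (6.6) give
$$\gamma_{n+1}-\gamma_n=-(1+o(1))p_n^2 .$$
In particular $\gamma_n>0$ for large $n$. With $\sigma_n=p_n+\gamma_n$, (6.5) gives
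$$p_{n+1}-p_n=-\gamma_np_n+o(p_n\sigma_n).$$
The increment of $\sigma_n^2$ is thus $-(2+o(1))p_n\sigma_n^2$, while that of $p_n^2-\gamma_n^2$ is $o(p_n\sigma_n^2)$. Summing from $n$ to $\infty$ gives $p_n^2-\gamma_n^2=o(\sigma_n^2)$, that is, $p_n\sim\gamma_n$. Then $1/\gamma_{n+1}-1/\gamma_n\to1$, so $p_n\sim1/n$. This is (1.3). ∎

## 7. Proofs of Theorem 2 and Corollary 4

*Proof of Theorem 2.* Assume that $0\in\Omega$ and that $u$ does not decay. By (2.1), $N$ is bounded, $\int^\infty\|u_t\|_2^2<\infty$, and $\|\nabla u\|_2^2\le C(1+\|u_t\|_2)$ for $t\ge1$. Pohozaev's identity gives
$$\frac d{dt}\Big(\int|x|^2e(u)-\tfrac12N^2\Big)=-\int|x|^2u_t^2-\int_{\partial\Omega}(x\cdot\nu)(\partial_\nu u)^2.$$
The bracket is bounded along a sequence of times tending to infinity, and $x\cdot\nu\ge c>0$. Hence $\int^\infty\int_{\partial\Omega}(\partial_\nu u)^2<\infty$.

The Dirichlet heat kernel at time $1$ is at least $c\varphi_1(x)\varphi_1(y)$, so $|\partial_\nu u(t+1)|\ge cm(t)$. It follows that
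$$\int^\infty m^2\,dt<\infty .$$
By (F5), $m\to0$. Thus $N\to0$ along times at which $\|u_t\|_2\le1$, and hence along all times.

Given $t_j\to\infty$, choose $t_j'\in[t_j,t_j+1]$ with $X(t_j')\to0$. By (F4), the measures $u(t_j')^6dx$ converge along a subsequence to a finite sum of atoms. The atoms lie in $\Omega$ by (4.2), and $|\nabla u(t_j')|^2dx$ has the same limit by (2.7). Lemma 2.2 and (4.2) now give (6.1), with all $\Theta_i>0$. There is at least one atom, since solutions with small sup norm decay.

Since $t_j$ was arbitrary, (6.2) gives $N(t)\le Cm(t+2)$ for all large $t$. Hence $\int^\infty X^2<\infty$.

Now choose $t_j\to\infty$ with $m(t_j)=\max_{t\ge t_j}m(t)$, and let $q$ be the resulting configuration. By (F6), Proposition 3.5 applies near each $q_i$, with $m_j=m(t_j)$ and $I=(0,\infty)$. So $\Theta_i=S$. At the times $t_j'$ we have $g_i\to0$ in $L^2$ and $E(v_i)\to S$. By (F2), $d_i\to0$, and hence $\mathfrak d(t_j')\to0$. Proposition 6.1 applies.

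It remains to check that $\gamma(q)=0$ implies $\nabla\gamma(q)\ne0$. Differentiate the scaling relation $M_0^{L\Omega}(Lq)=L^{-1}M_0^\Omega(q)$ at $L=1$. Hadamard's variation formula for $G_0$, together with $M_0b=0$, gives
$$\sum_iq_i\cdot\nabla_{q_i}\gamma=\int_{\partial\Omega}(x\cdot\nu)(\partial_\nu\Phi_q)^2>0.\qquad∎$$

*Proof of Corollary 4.* By comparison, continuous dependence and the stability of $0$, the values of $\alpha$ giving decay form an interval $[0,\alpha^*)$ with $\alpha^*>0$. By (F5), $\alpha^*<\infty$.

The solution for $\alpha^*$ is a limit of global solutions. So it satisfies $E\ge0$ and $m\le C$ as long as it exists. It is bounded near $\partial\Omega$ by (4.2), and it has no interior blow-up point by Theorem 1(b). It is therefore global, and Theorem 2 applies.

Quittner and Souplet [QS, Theorem 1(ii)] proved that, in a bounded domain, every other solution lying above a global unbounded solution blows up in finite time. This covers $\alpha>\alpha^*$, and Theorem 1(a) gives the rate. ∎

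## 8. Proof of Theorem 3

Fix small constants $\mu\ll\varepsilon\ll\delta^6$, chosen in the order $\delta,\varepsilon,\mu$. Consider the data
$$u(0)=\sum_i(1+\alpha_i)\chi_iU_{\mu,z_i},\qquad|\alpha_i|\le\delta,\quad z_i-q_i\in[-\delta,\delta]^3.$$
Put $J(t)=\int_0^tX^2$. As long as $J\le\varepsilon$, Lemma 5.1 gives $\mathfrak d\le C\delta$, and $(N^2)'\le X^2$ gives $N^2\le C\varepsilon$.

**Step 1: no blow-up while $J\le\varepsilon$.** As in Step 1 of Proposition 6.1, $\int\|u\|_{L^\infty(\Omega'')}^4dt<\infty$. So $u$ stays bounded near $\partial\Omega$. Theorem 1(b) excludes interior blow-up.

Fix $T_0>0$. Let $\tau$ be the smaller of $T_0$ and the first time at which $J=\varepsilon$. Since $J$ is strictly increasing, $\tau$ and $u(\tau)$ depend continuously on $(\alpha,z)$.

**Step 2: shooting.** Consider the continuous map
$$(\alpha,z)\mapsto\Big(\int v_i(\tau)^6-3S,\ \ \zeta_i(\tau)-q_i\Big)_{i=1}^k.$$
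By (5.3) and (5.4), $\zeta_i(\tau)=z_i+O(\delta^2)$.

If $\alpha_i=\pm\delta$, then $E(v_i)\le S-c\delta^2+C\varepsilon<S$ on $[0,\tau]$. By the sharp Sobolev inequality, $\int v^6=3S$ implies $E(v)\ge S$. So $\int v_i^6-3S$ keeps its initial sign, which is that of $\alpha_i$.

The Poincaré–Miranda theorem now gives a zero of the map. For the corresponding solution,
$$E(v_i(\tau))\ge S\ \text{ for all }i,\qquad\zeta(\tau)=q.$$

**Step 3: this solution has $\tau=T_0$.** For $0\le t\le\tau$ put
$$I(t)=\int_t^\tau N^2,\qquad D=\int_t^\tau\|u_t\|_2^2,\qquad\bar N=\sup_{[t,\tau]}N,\qquad\omega(t)=N(t)^2+\big(E(u(t))-kS\big)_+.$$
We claim that, with $C$ independent of $T_0$ and $\mu$,
$$I(t)+D\le C\omega(t)^{1/2}.\tag{8.1}$$

We have $\|\nabla u\|_2^2\ge\sum_{i=0}^k\|\nabla(\chi_iu)\|_2^2-CN^2$ and
$$\int u^6-\sum_{i\ge1}\int v_i^6\le3\int\chi_0^2u^6\le C\mathfrak d^4\|\nabla(\chi_0u)\|_2^2.$$
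Hence $E(u(\tau))\ge kS-C_1N(\tau)^2$, and so
$$D\le\omega(t)+C_1\bar N^2.\tag{8.2}$$
Use Lemma 5.2(a) with $\eta=1/(16C_1)$.

If $\gamma(q)>0$, it gives $(N^2)'\le-\gamma(q)N^2+2\eta\|u_t\|_2^2$. Thus
$$\bar N^2+\gamma(q)I(t)\le2N(t)^2+4\eta D.$$
With (8.2), this proves (8.1).

If $\gamma(q)=0$, Lemma 5.2(b) and $\nabla\gamma(q)\ne0$ give $\gamma(\zeta)'\le-cN^2+C\|u_t\|_2^2$. Since $\gamma(\zeta(\tau))=0$,
$$\gamma(\zeta(t'))\ge cI(t')-CD,\qquad|\gamma(\zeta(t'))|\le C\varepsilon\qquad(t\le t'\le\tau).$$
Insert these bounds in Lemma 5.2(a) and integrate, using $I'=-N^2$. The result is
$$\bar N^2+cI(t)^2\le2N(t)^2+(4\eta+C\varepsilon)D+C\sqrt\varepsilon\,\bar NI(t).$$
With (8.2), this gives $\bar N^2+I(t)^2+D\le C\omega(t)$. So (8.1) holds in this case too.

As $\mu\to0$, $\omega(0)\to0$ uniformly in $(\alpha,z)$. For small $\mu$, (8.1) therefore gives $J(\tau)<\varepsilon$. Hence $\tau=T_0$. By (5.3) and (8.1),
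$$|\zeta(t)-q|\le C\omega(t)^{1/2}\qquad(0\le t\le T_0).\tag{8.3}$$

**Step 4: the limit $T_0\to\infty$.** Pass to a limit of the parameters $(\alpha,z)$. The limiting solution has $J\le\varepsilon$ as long as it exists. By Step 1 it is global, and it satisfies (8.3) for all $t$.

Choose $t_j\to\infty$ with $X(t_j)\to0$. By (5.2) and (F2), $d_i(t_j)\to0$ and $\|u(t_j)\|_{H^2(\Omega'')}\to0$. So $\omega(t_j)\to0$, and (8.3) gives $\mathfrak d(t_j)\to0$. Proposition 6.1 completes the proof. ∎

## References

- [AdP] G. Ageno, M. del Pino, *Infinite time blow-up for the three dimensional energy critical heat equation in bounded domains*, arXiv:2301.10442.
- [AGHH] S. Albeverio, F. Gesztesy, R. Høegh-Krohn, H. Holden, *Solvable Models in Quantum Mechanics*, Springer, 1988.
- [BE] G. Bianchi, H. Egnell, *A note on the Sobolev inequality*, J. Funct. Anal. 100 (1991).
- [CdPM] C. Cortázar, M. del Pino, M. Musso, *Green's function and infinite-time bubbling in the critical nonlinear heat equation*, J. Eur. Math. Soc. 22 (2020).
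- [CGS] L. Caffarelli, B. Gidas, J. Spruck, *Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth*, Comm. Pure Appl. Math. 42 (1989).
- [CMR] C. Collot, F. Merle, P. Raphaël, *Dynamics near the ground state for the energy critical nonlinear heat equation in large dimensions*, Comm. Math. Phys. 352 (2017).
- [dP+] M. del Pino, M. Musso, J. Wei, Q. Zhang, Y. Zhou, *Type II finite time blow-up for the three dimensional energy critical heat equation*, preprint (2020).
- [Du] S.-Z. Du, *On partial regularity of the borderline solution of semilinear parabolic equation with critical growth*, Adv. Differential Equations 18 (2013).
- [FG] A. Figalli, F. Glaudo, *On the sharp stability of critical points of the Sobolev inequality*, Arch. Ration. Mech. Anal. 237 (2020); arXiv:1905.08203.
- [FHV] S. Filippas, M. Herrero, J. Velázquez, *Fast blow-up mechanisms for sign-changing solutions of a semilinear parabolic equation with critical nonlinearity*, Proc. R. Soc. Lond. A 456 (2000).
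- [GaK] V. Galaktionov, J. King, *Composite structure of global unbounded solutions of nonlinear heat equations with critical Sobolev exponents*, J. Differential Equations 189 (2003).
- [GiK] Y. Giga, R. Kohn, *Asymptotically self-similar blow-up of semilinear heat equations*, Comm. Pure Appl. Math. 38 (1985).
- [GV] V. Galaktionov, J. L. Vázquez, *Continuation of blow-up solutions of nonlinear heat equations in several space dimensions*, Comm. Pure Appl. Math. 50 (1997).
- [Kim] T. Kim, *No bubble trees for the 1-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in low dimensions*, arXiv:2608.22447.
- [KM] K. Kim, F. Merle, *Rigidity results in multi-bubble dynamics for non-radial energy-critical heat equation*, arXiv:2601.12517.
- [LZ] Y. Y. Li, M. Zhu, *Yamabe type equations on three dimensional Riemannian manifolds*, Commun. Contemp. Math. 1 (1999).
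- [MM] H. Matano, F. Merle, *On nonexistence of type II blowup for a supercritical nonlinear heat equation*, Comm. Pure Appl. Math. 57 (2004).
- [MS] M. Musso, D. Salazar, *Multispike solutions for the Brezis–Nirenberg problem in dimension three*, J. Differential Equations 264 (2018).
- [NST] W.-M. Ni, P. Sacks, J. Tavantzis, *On the asymptotic behavior of solutions of certain quasilinear parabolic equations*, J. Differential Equations 54 (1984).
- [PQS] P. Poláčik, P. Quittner, Ph. Souplet, *Singularity and decay estimates in superlinear problems via Liouville-type theorems, II*, Indiana Univ. Math. J. 56 (2007).
- [QS] P. Quittner, Ph. Souplet, *Threshold, subthreshold and global unbounded solutions of superlinear heat equations*, arXiv:2504.11813.
- [St] M. Struwe, *A global compactness result for elliptic boundary value problems involving limiting nonlinearities*, Math. Z. 187 (1984).
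- [Su] T. Suzuki, *Semilinear parabolic equation on bounded domain with critical Sobolev exponent*, Indiana Univ. Math. J. 57 (2008).
- [WW] K. Wang, J. Wei, *Refined blowup analysis and nonexistence of Type II blowups for an energy critical nonlinear heat equation*, arXiv:2101.07186.
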